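\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\M{\mathcal{M}}
\newcommand\Pri{\mathcal{P}}
\newcommand\D{\mathcal{D}}
\newcommand\vv{\mathbf{v}}
\newcommand\Berl{\operatorname{Berl}}
\newcommand\disc{\operatorname{disc}}
\newcommand\res{\operatorname{res}}

\begin{document}

\title[Correlations of the M\"obius function over function fields]{Correlation and uniformity results for the M\"obius function over $\F_q[t]$}
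\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Using weighted multiple averages for the translation action of $\F_q[t]\cong\F_p^\omega$, we prove Chowla's conjecture over $\F_q[t]$ for every even $q$, including $q=2$, with a power saving that is uniform in the shifts. For every $q$ we show that the M\"obius function is Gowers uniform on almost all short intervals, saving a power of the length of the interval however slowly this length grows. From this we deduce the logarithmically averaged Chowla conjecture of all orders over every finite field.
\end{abstract}

\maketitle

\section{Introduction}

Chowla's conjecture \cite{chowla} predicts that the M\"obius function of the integers does not correlate with any finite product of its own shifts. The same question can be asked in the ring $\F_q[t]$ of polynomials over a fixed finite field of characteristic $p$. The additive group of this ring is a copy of $\F_p^\omega$, the direct sum of countably many copies of $\F_p$. The sums in question are therefore finitary versions of the multiple correlations for $\F_p^\omega$-actions that were analysed by Bergelson, Tao and Ziegler \cite{btz}.

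In \cite{btz}, such a correlation is evaluated by splitting the functions into characters, and then using a generalized van der Corput lemma to discard every factor but one, whose Gowers-Host-Kra seminorm vanishes. When the plain average gives the wrong answer, a non-negative weight of mean one is inserted, following Frantzikinakis \cite{nikos}, to concentrate the average where it behaves well. Our treatment of the M\"obius function resembles this scheme in outline. Discriminants supply the splitting into characters, and the weights select polynomials whose derivatives factorize. The main results are stated in the second half of this introduction.

\subsection{Correlations and local uniformity}

Let $G:=\F_q[t]$. We write $G_L$ for the subgroup of polynomials of degree less than $L$, and $\M_N := t^N+G_N$ for the set of monic polynomials of degree $N$. A \emph{prime} is a monic irreducible polynomial, $\Pri_m$ is the set of primes of degree $m$, and $|d|:=q^{\deg d}$. If a monic polynomial $x$ has $r$ prime factors, counted with multiplicity, the Liouville function is $\lambda(x):=(-1)^r$. The M\"obius function $\mu(x)$ equals $\lambda(x)$ for squarefree $x$, and is zero otherwise. We use $\E$ for the average over a finite set, and all $L^r$ norms refer to uniform probability measures.

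\begin{conjecture}[Chowla's conjecture for polynomials]\label{chowla-conj} Fix $q$, distinct $h_1,\ldots,h_k\in G$, and exponents $a_1=1$ and $a_2,\ldots,a_k\in\{1,2\}$. Then
$$ \lim_{N\to\infty}\E_{x\in\M_N}\,\mu(x+h_1)^{a_1}\cdots\mu(x+h_k)^{a_k}=0.$$
\end{conjecture}

The \emph{logarithmically averaged} form of the conjecture asks for convergence after a further average over the degree $N$.

Sawin and Shusterman \cite{ss} proved Chowla's conjecture, with a power saving, when $p$ is odd and $q>p^2k^2e^2$. They asked whether their results extend to characteristic two. Their condition excludes all prime fields, and over any one field it allows only finitely many $k$. For arbitrary $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{kmt} obtained the logarithmically averaged form for $k=2$. Two-point correlations have also been approached through ratios of $L$-functions \cite{gwx}. The different regime in which $N$ is fixed and $q\to\infty$ was treated by Carmon and Rudnick \cite{cr} and Carmon \cite{carmon}. For the integers, see \cite{tao} and \cite{tt} for the logarithmically averaged form with $k=2$ and with $k$ odd, and the preprint \cite{openai} for ordinary averages with $k=2$.

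Correlations of higher order are governed by the following seminorms \cite{gowers}, \cite{hk}. Write $\partial_vF(x):=F(x+v)\overline{F(x)}$, and $\partial_\vv:=\partial_{v_1}\cdots\partial_{v_k}$ for $\vv=(v_1,\ldots,v_k)$.

\begin{definition}[Gowers-Host-Kra seminorms] Let a finite abelian group $V$ act on a finite set $X$, the action being written additively. For $F\colon X\to\C$ and $k\geq1$, set
$$ \|F\|_{U^k(X;V)}:=\big(\E_{\vv\in V^k}\E_{x\in X}\,\partial_\vv F(x)\big)^{1/2^k}.$$
\end{definition}

Thus $\|\mu\|_{U^k(\M_N;G_L)}$ is an average of the Gowers norms of $\mu$ on the short intervals $x+G_L$. The \emph{local uniformity conjecture} asserts that it tends to zero whenever $L$ tends to infinity with $N$, however slowly. Tao \cite{tao-equiv} formulated this for the integers, and showed that its logarithmically averaged form is equivalent to the logarithmically averaged Chowla conjecture. The case $k=1$ is the analogue of the Matom\"aki-Radziwi{\l}{\l} theorem \cite{mr}; it is proved in \cite{kmt}, with the bound $O(\frac{\log L}{L}+N^{-1/18+o(1)})$ for the variance. The case $k=2$ is the Fourier uniformity conjecture. Results for the integers on sufficiently long intervals can be found in \cite{mrttz} and \cite{pilatte}, and correlations of $\mu$ with polynomial phases on full intervals of $\F_q[t]$ are bounded in \cite{bl} and \cite{mir}.

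\subsection{New results}

Our first result settles Conjecture \ref{chowla-conj} in characteristic two.

\begin{theorem}[Chowla in characteristic two]\label{even} Let $q$ be a power of $2$, let $k\geq1$, and let $a_1=1$ and $a_2,\ldots,a_k\in\{1,2\}$. Then
$$ \big|\E_{x\in\M_N}\,\mu(x+h_1)^{a_1}\cdots\mu(x+h_k)^{a_k}\big|\leq C_{q,k}\,q^{-N/2^{20k}}$$
for all $N\geq1$ and all distinct $h_1,\ldots,h_k\in G_N$, where $C_{q,k}$ depends only on $q$ and $k$.
\end{theorem}

The proof occupies Sections \ref{product-sec} and \ref{even-sec}. Next, we obtain the local uniformity conjecture over every finite field, with a power saving.

\begin{theorem}[Local uniformity]\label{local} For every prime power $q$ and every $k\geq1$ there are $C,\delta>0$ such that
$$ \|f\|_{U^k(\M_N;G_L)}\leq Cq^{-\delta L}$$
for $f\in\{\mu,\lambda\}$ and all $1\leq L\leq N$.
\end{theorem}

This is proved in Section \ref{local-sec}. Call $\phi\colon V\to\C$ a \emph{phase polynomial of degree $<k$} if $|\phi|=1$ and $\partial_\vv\phi=1$ for all $\vv\in V^k$. By Lemma \ref{basic}(iii) below, Theorem \ref{local} gives
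$$ \E_{x\in\M_N}\sup_\phi\big|\E_{h\in G_L}\mu(x+h)\phi(h)\big|\leq Cq^{-\delta L},$$
with the supremum taken over the phase polynomials of degree $<k$ on $G_L$. Polynomials are the functions that generate the characteristic factors in \cite{btz}, so this suggests that the correlations of $\mu$ should vanish. The next theorem confirms this for almost all degrees.

\begin{theorem}[Chowla in uniform density]\label{density} Let $q$ be any prime power, and let $h_1,\ldots,h_k\in G$ be distinct. Let $f_1\in\{\mu,\lambda\}$, and let $f_2,\ldots,f_k$ be multiplicative functions on the monic polynomials which take values in $\{-1,0,1\}$ and do not vanish at primes. Put
$$ c_N:=\E_{x\in\M_N}f_1(x+h_1)\cdots f_k(x+h_k)$$
if $N>\max_i\deg h_i$, and $c_N:=0$ otherwise. Then for all integers $A\geq0$ and $T\geq3$,
$$ \frac1T\sum_{A<N\leq A+T}|c_N|^2\leq\frac{C}{\log\log T},$$
where $C$ depends only on $q$ and $h_1,\ldots,h_k$.
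\end{theorem}

We prove this in Section \ref{density-sec}. The Cauchy-Schwarz inequality and the identity $1_{\lambda=\pm1}=(1\pm\lambda)/2$ give the following consequence.

\begin{corollary}[Logarithmic Chowla] The logarithmically averaged form of Conjecture \ref{chowla-conj} holds for every $q$ and every $k$. Moreover, $(\lambda(x+h_1),\ldots,\lambda(x+h_k))$ takes each of its $2^k$ possible values with logarithmic density $2^{-k}$.
\end{corollary}

For odd $q$ this falls short of Conjecture \ref{chowla-conj} itself, since we do not exclude an exceptional set of degrees of zero Banach density. Remark \ref{why} explains the obstacle.

Our starting point is the observation of Sawin and Shusterman \cite{ss}, related to work of Conrad, Conrad and Gross \cite{ccg}, that for odd $p$ the function $s\mapsto\mu(x+s^p)$ is essentially a shifted Dirichlet character whose modulus is the derivative $x'$. When $x'$ factorizes well, the resulting short sums yield to the $q$-van der Corput method of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gr} (see also \cite{cgz}). This covers a positive proportion of all $x$. To reach the others we apply it to $gx$ for many primes $g$. The weights that detect a good factorization of $(gx)'$ are invariant under different subgroups for different $g$. This makes them nearly orthogonal, so that their average over $g$ is close to the constant $1$. The use of dilates by primes here is in the spirit of the Daboussi-K\'atai argument \cite{katai}. In characteristic two, the Dirichlet character is replaced by a product formula which we derive from Berlekamp's discriminant. Finally, Theorem \ref{density} follows from Theorem \ref{local} by Tao's entropy decrement argument \cite{tao}, \cite{tao-equiv}, which was adapted to two-point correlations over $\F_q[t]$ in \cite{kmt}.

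Implied constants may depend on $q$ and $k$ throughout.

\section{Gowers-Host-Kra seminorms and a van der Corput lemma}

The facts in this section are standard. Let a finite abelian group act on a finite set $X$. For a subgroup $V$, let $P_VF(x):=\E_{v\in V}F(x+v)$. This is an orthogonal projection, and $P_VP_{V'}=P_{V+V'}$.

\begin{lemma}[Basic properties]\label{basic} Let $F\colon X\to\C$ and $k\geq 1$.
\begin{itemize}
\item[(i)] $\|\cdot\|_{U^k(X;V)}$ is a seminorm, and $\|F\|_{U^k(X;V)}^{2^k}\leq\|F\|_\infty^{2^k-1}\|F\|_1$.
\item[(ii)] If $V'$ is a subgroup of $V$, then $\|F\|_{U^k(X;V)}\leq\|F\|_{U^k(X;V')}$.
\item[(iii)] One has $\E_x\sup_\phi|\E_{v\in V}F(x+v)\phi(v)|\leq\|F\|_{U^k(X;V)}$, where $\phi$ ranges over the phase polynomials of degree $<k$ on $V$.
\end{itemize}
\end{lemma}

\begin{proof} The quantity $\|F\|_{U^k(X;V)}$ is the $L^{2^k}$ norm in $x$ of the Gowers $U^k$ norm of $v\mapsto F(x+v)$. The Gowers norm obeys the triangle inequality, dominates the absolute value of the mean, and is unchanged by multiplication by a phase polynomial of degree $<k$. This gives (iii) and the first part of (i). The second part is clear from the definition. For (ii), note that
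$$\E_{v\in V}\E_x\partial_vF_1(x)=\|P_VF_1\|_2^2\leq\|P_{V'}F_1\|_2^2=\E_{v\in V'}\E_x\partial_vF_1(x)$$
for any $F_1$, and apply this to each of the variables $v_1,\ldots,v_k$ in turn.
\end{proof}

We say that $\Psi\colon X\to\C$ has \emph{degree $<D$ along $V$} if $|\Psi|\leq1$ and, for each $x$, the function $v\mapsto\Psi(x+v)$ is a scalar multiple (possibly zero) of a phase polynomial of degree $<D$ on $V$. For $D=1$ this means that $\Psi$ is $V$-invariant. The next lemma plays the role of the generalized van der Corput lemmas in \cite[Section 3]{btz}.

\begin{lemma}[Generalized van der Corput lemma]\label{vdc} Suppose that $\Psi_j$ has degree $<D$ along a subgroup $V_j$, for $1\leq j\leq r$. Then for any $F\colon X\to\C$,
$$ |\E_xF(x)\Psi_1(x)\cdots\Psi_r(x)|^{2^{rD}}\leq\E_{\vv\in V_1^D\times\cdots\times V_r^D}|\E_x\partial_\vv F(x)|.$$
\end{lemma}

\begin{proof} We induct on $r$, the case $r=0$ being trivial. By Lemma \ref{basic}(iii),
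$$ |\E_xF\Psi_1\cdots\Psi_r|^{2^D}\leq\E_{\vv\in V_r^D}\Big|\E_x\,\partial_\vv F\prod_{j<r}\partial_\vv\Psi_j\Big|.$$
Each $\partial_\vv\Psi_j$ again has degree $<D$ along $V_j$. Raise both sides to the power $2^{(r-1)D}$, and apply Jensen's inequality and the induction hypothesis.
\end{proof}

\section{Discriminants and complete sums}

We now collect the arithmetic facts that we need. The prime polynomial theorem gives $q^m/2m\leq|\Pri_m|\leq q^m/m$ and $|\Pri_m|=q^m/m+O(q^{m/2})$. Let
$$ H:=\F_q[t^p]=\{s^p:s\in G\},\qquad H_L:=H\cap G_L.$$
Then $H$ is the kernel of differentiation, and $H_L=\{s^p:s\in G_{\lceil L/p\rceil}\}$.

Let $x$ be monic of degree $N$, with roots $\alpha_1,\ldots,\alpha_N$. Suppose that $x'$ is non-zero, with leading coefficient $a$. Then
\begin{equation}\label{disc}
\disc x=\pm\prod_ix'(\alpha_i)=\pm a^N\prod_{x'(\beta)=0}x(\beta),
\end{equation}
where roots are counted with multiplicity and the signs depend only on $N$ and $\deg x'$. For odd $q$, Pellet's formula (see \cite{cr}) states that $\mu(x)=(-1)^N\chi(\disc x)$, with $\chi$ the quadratic character of $\F_q$. Hence
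\begin{equation}\label{pellet}
\mu(x)=\pm\prod_{\pi^e\|x'}\chi_\pi(x)^e,
\end{equation}
where $\chi_\pi$ is the quadratic character modulo the prime $\pi$, and the sign depends only on $N$ and $x'$. For even $q$ and squarefree $x$, Berlekamp's theorem \cite{berl} (see \cite[Section 2]{carmon}) states that
\begin{equation}\label{berl}
\mu(x)=(-1)^N\psi(\Berl x),\qquad\Berl x:=\sum_{i<j}\frac{\alpha_i\alpha_j}{(\alpha_i+\alpha_j)^2},
\end{equation}
where $\psi(y):=(-1)^{\operatorname{Tr}_{\F_q/\F_2}y}$. By the theorem on symmetric polynomials, $\disc x\cdot\Berl x$ is a polynomial in the coefficients of $x$.

We use two cases of Weil's bound; see \cite[Chapter II]{schmidt} and \cite[Section 3]{carmon}.

\begin{theorem}[Weil]\label{weil} Let $E$ be a finite field, let $J\geq1$, and let $b_1,\ldots,b_J\in E$ be distinct.
\begin{itemize}
\item[(i)] If $|E|$ is odd, $\chi$ is the quadratic character and $\psi$ is any additive character, then $|\sum_{z\in E}\chi(\prod_j(z+b_j))\psi(z)|\leq J|E|^{1/2}$.
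\item[(ii)] If $\psi$ is a non-trivial additive character and $a_1,\ldots,a_J\in E$ are not all zero, then $\sum_{z\neq-b_1,\ldots,-b_J}\psi(\sum_j\frac{a_j}{z+b_j})=O(J|E|^{1/2})$.
\end{itemize}
\end{theorem}

\begin{lemma}[Residues of derivatives]\label{deriv} If $d$ is squarefree and $x$ is uniformly distributed modulo $d^2$, then $x'$ is uniformly distributed modulo $d$. If $p$ is odd, $\pi$ is prime and $x$ is uniformly distributed modulo $\pi^3$, then $x'$ is uniformly distributed modulo $\pi^2$.
\end{lemma}

\begin{proof} Differentiation induces homomorphisms $G/d^2G\to G/dG$ and $G/\pi^3G\to G/\pi^2G$. The first is surjective because $(du)'\equiv d'u\pmod d$ and $d'$ is invertible modulo $d$. The second is surjective by the same fact together with $(\pi^2u)'\equiv2\pi\pi'u\pmod{\pi^2}$.
\end{proof}

\section{A special case: derivatives that factorize}\label{special-sec}

In this section and the next, $p$ is odd and $M$ is a large integer. We begin with the polynomials for which cancellation can be seen directly.

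\begin{definition}[Good polynomials] A polynomial $z\in\M_M$ is \emph{good} if $z'=\pi_0d_1\cdots d_r$ with $r\leq2p+2$, where $\pi_0$ is a prime with $\frac{M}{4p}\leq\deg\pi_0\leq\frac{3M}{2p}$, and each $d_j$ is coprime to $\pi_0$ and has degree at most $\frac{3M}{4p}$.
\end{definition}

\begin{proposition}[Cancellation along $p$-th powers]\label{line} There is $c>0$, depending only on $p$, with the following property. Let $z\in\M_M$ be good, let $g\in\Pri_m$ with $m\leq M/(20p)$, and put $U:=g^pH_{M-pm}$. If $J\geq1$ and $y_1,\ldots,y_J\in H$ are distinct and have degree less than $M/(4p)$, then
$$ \E_{u\in U}\prod_{i=1}^J\mu(z+u+y_i)=O_J(q^{-cM}).$$
\end{proposition}

\begin{proof} We have $U=\{(gs)^p:s\in G_\ell\}$ with $\ell=\lceil M/p\rceil-m\geq\frac{19M}{20p}$. All the polynomials $z+u+y_i$ have derivative $z'$. By \eqref{pellet}, the product being averaged is therefore $\pm F(u)\Psi_1(u)\cdots\Psi_r(u)$ with a fixed sign, where
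$$ F(u):=\chi_{\pi_0}\Big(\prod_i(z+u+y_i)\Big),$$
and $\Psi_j$ is bounded by $1$ and depends only on $u$ modulo $d_j$. In particular $\Psi_j$ is invariant under
$$ V_j:=\{(gd_js)^p:s\in G_{\lfloor M/(5p)\rfloor}\},$$
which is a subgroup of $U$ because $\frac34+\frac15=\frac{19}{20}$. By Lemma \ref{vdc} with $D=1$, it suffices to show that
\begin{equation}\label{line-goal}
\E_{\vv\in V_1\times\cdots\times V_r}|\E_{u\in U}\partial_\vv F(u)|\ll_Jq^{-M/(8p)}.
\end{equation}

Reduction modulo $\pi_0$ is injective on each $V_j$, and the $y_i$ are distinct modulo $\pi_0$. So for all but a proportion $O_J(q^{-M/(5p)})$ of the $\vv$, the elements $y_i+\omega\cdot\vv$, with $1\leq i\leq J$ and $\omega\in\{0,1\}^r$, are distinct modulo $\pi_0$. Fix such a $\vv$. The image of $U$ in the field $G/\pi_0G$ is an additive subgroup of order $\min(q^\ell,|\pi_0|)$, and its indicator function is an average of additive characters. Theorem \ref{weil}(i) thus gives
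$$ |\E_{u\in U}\partial_\vv F(u)|\ll_J\frac{|\pi_0|^{1/2}}{\min(q^\ell,|\pi_0|)}\leq\max\big(q^{-M/(5p)},q^{-M/(8p)}\big),$$
and \eqref{line-goal} follows.
\end{proof}

\section{Construction of the weights}\label{weight-sec}

Call a prime \emph{admissible} if its degree lies between $(1-\frac3{2p})\frac M{2p}$ and $(1-\frac5{4p})\frac M{2p}$. Such a prime has degree between $\frac M{4p}$ and $\frac M{2p}$. Let $\D$ be the set of products of $2p$ distinct admissible primes, and let $\sigma:=\sum_{d\in\D}1/|d|$. By the prime polynomial theorem, $\sigma$ tends to a positive limit as $M\to\infty$. For $z\in\M_M$ define
$$ W(z):=\sigma^{-1}1_{z'\neq0}\sum_{d\in\D}1_{d\mid z'}.$$
A non-zero $z'$ has at most $4p$ admissible prime factors, so $0\leq W\ll1$.

\begin{lemma}[Support of the weight]\label{support} If $W(z)>0$ and $z'$ is not divisible by the square of an admissible prime, then $z$ is good.
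\end{lemma}

\begin{proof} We have $z'=\pi_1\cdots\pi_{2p}y$ with the $\pi_i$ admissible and $\deg y<\frac{3M}{2p}$. If $y$ has a prime factor of degree greater than $\frac{3M}{4p}$, take it as $\pi_0$, and take $\pi_1,\ldots,\pi_{2p},y/\pi_0$ as the $d_j$. Otherwise, write $y$ as a product of as few factors of degree at most $\frac{3M}{4p}$ as possible. Any two of these have total degree greater than $\frac{3M}{4p}$, so there are at most three of them. Take these factors and $\pi_2,\ldots,\pi_{2p}$ as the $d_j$, and let $\pi_0:=\pi_1$.
\end{proof}

\begin{lemma}[The weight in progressions]\label{type1} Let $0\leq T<\frac M{4p}$, let $Q\neq0$ have degree at most $T$, and let $B:=QG_{M-T}$. Then the mean of $W$ on any coset of $B$ in $\M_M$ is $1+O(Mq^{2T-M/(4p)})$.
\end{lemma}

\begin{proof} The derivatives of the elements of $B$ form an $\F_q$-subspace $B'$ of $G_M$, of codimension at most $T+M/p+1$. As $z$ ranges over a coset of $B$, the derivative $z'$ is uniformly distributed on a coset of $B'$. Removing the factor $1_{z'\neq0}$ from $W$ therefore changes the mean by $O(|\D|/|B'|)=O(q^{T-M/(4p)})$.

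Let $\res$ denote the coefficient of $t^{-1}$ in a Laurent series in $1/t$, and let $\psi$ be a non-trivial additive character of $\F_q$. Then
$$ 1_{d\mid z'}=\frac1{|d|}\sum_{\deg a<\deg d}\psi(\res(az'/d)).$$
The terms with $a=0$ contribute exactly $1$ to the mean of $W$. Call a non-zero proper fraction $\theta$ \emph{exceptional} if $\res(\theta y)=0$ for all $y\in B'$. The remaining terms have mean zero unless $a/d$ is exceptional.

Suppose that an exceptional $a/d$ has a denominator $d_1$ of degree $e$ when written in lowest terms. Then $e\leq(1-\frac5{4p})M$. Since $d_1$ is squarefree and coprime to $Q$, we must also have $2e>M-T$; otherwise $B'$ would map onto $G/d_1G$ by Lemma \ref{deriv}. The first $M$ Laurent coefficients of an exceptional fraction lie in the annihilator of $B'$, so there are at most $q^{T+M/p+1}$ choices for them. A proper fraction with denominator of degree $e$ is determined by its first $2e$ coefficients. The number of exceptional fractions that occur with a given $e$ is thus at most
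$$ q^{T+M/p+1}\max(1,q^{2e-M})\leq q^{2T+1+2e-(1-1/p)M}.$$
Each occurs with total weight $\sum_{d\in\D:\,d_1\mid d}1/|d|\ll Mq^{-e}$. Summing over $e\leq(1-\frac5{4p})M$ gives the claim.
\end{proof}

We now show that the dilates of $W$ cover almost all polynomials evenly.

\begin{proposition}[Averaging the dilates]\label{average} Let $N$ be large, let $1\leq m\leq N/(20p^3)$, and put $M:=N+m$. For $g\in\Pri_m$ and $x\in\M_N$, let $w_g(x):=W(gx)$. Then
$$ \|\E_{g\in\Pri_m}w_g-1\|_2^2\ll mq^{-m/p}.$$
\end{proposition}

\begin{proof} The value $w_g(x)$ depends only on $(gx)'$, so $w_g$ is invariant under the subgroup
\begin{equation}\label{vg}
V_g:=g^{p-1}H_{N-(p-1)m}
\end{equation}
of $G_N$. Identify $\M_N$ with $G_N$ by translation, and let $a_g(\xi)$ be the Fourier coefficient of $w_g-1$ at a character $\xi$ of $G_N$. Let $I(\xi)$ be the set of $g\in\Pri_m$ for which $\xi$ is trivial on $V_g$. Then $a_g(\xi)=0$ unless $g\in I(\xi)$. The field $K:=\F_q(t)$ has basis $1,t,\ldots,t^{p-1}$ over $K^p=\F_q(t^p)$. Call $\xi$ \emph{major} if the elements $g^{p-1}$ with $g\in I(\xi)$ span $K$ over $K^p$, and \emph{minor} otherwise.

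Let $\xi$ be minor. Then some non-zero $K^p$-linear form $\Lambda$ on $K$ satisfies $\Lambda(g^{p-1})=0$ for all $g\in I(\xi)$. Now $\Lambda(g^{p-1})$ is a polynomial of degree $p-1$ in the coordinates of $g$. It is not the zero polynomial, because $\Lambda(g^{p-1})=g^p\Lambda(1/g)$ for all non-zero $g\in K$. As $g$ ranges over $G_{m+1}$, its coordinates range independently over sets of size at least $q^{\lfloor(m+1)/p\rfloor}$. The Schwartz-Zippel lemma gives $|I(\xi)|\ll q^{m-m/p}\ll mq^{-m/p}|\Pri_m|$. By Cauchy-Schwarz and Plancherel's identity,
$$ \sum_{\xi\text{ minor}}|\E_ga_g(\xi)|^2\ll mq^{-m/p}\,\E_g\|w_g-1\|_2^2\ll mq^{-m/p}.$$

Now let $\xi$ be major, and choose $g_1,\ldots,g_p\in I(\xi)$ such that the $g_i^{p-1}$ form a basis. The coordinates of the $g_i^{p-1}$ lie in $H$ and have degree at most $(p-1)m$. Their determinant $Q$ is non-zero and has degree at most $p(p-1)m$. By Cramer's rule, each $Qt^j$ with $0\leq j<p$ is a combination of the $g_i^{p-1}$ with coefficients in $H$ of degree at most $(p-1)^2m$. Hence
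$$ B:=QG_{N-p^2m}\subset V_{g_1}+\cdots+V_{g_p},$$
and $\xi$ is trivial on $B$. For any $g\in\Pri_m$, we apply Lemma \ref{type1} to $gB$ with $T=(p^2+1)m$, and obtain
$$ \sum_{\xi\text{ trivial on }B}|a_g(\xi)|^2=\|P_B(w_g-1)\|_2^2\ll M^2q^{4(p^2+1)m-M/(2p)}.$$
At most $q^{pm}$ subgroups $B$ arise in this way, and $(4p^2+p+5)m\leq5p^2m\leq M/(4p)$. So the major characters contribute $O(q^{-m})$ in total, and the claim follows.
\end{proof}

\section{Proof of local uniformity}\label{local-sec}

We now prove Theorem \ref{local}, beginning with the case where $f=\mu$ and $q$ is odd. By Lemma \ref{basic}(ii) we may assume, at the cost of decreasing $\delta$, that $L\leq N/(10p^2)$. We may also assume that $L$ is large. Put $m:=\lfloor L/(2p)\rfloor$ and $M:=N+m$, and let $w_g$ and $V_g$ be as in Proposition \ref{average}.

Set $F_g(x):=w_g(x)\mu(gx)$. Since $\mu(gx)=-\mu(x)$ unless $g\mid x$, that proposition gives a decomposition
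\begin{equation}\label{decomp}
\mu=-\E_{g\in\Pri_m}F_g+E,\qquad\|E\|_\infty\ll1,\quad\|E\|_1\ll m^{1/2}q^{-m/(2p)}
\end{equation}
on $\M_N$. By Lemma \ref{basic}(i), the seminorm of $E$ is acceptable, and it remains to bound that of each $F_g$.

Let $V:=V_g\cap G_L$, so that $|V|\geq q^m$. By Lemma \ref{basic}(ii) and the $V_g$-invariance of $w_g$,
$$ \|F_g\|_{U^k(\M_N;G_L)}^{2^k}\leq\E_{\vv\in V^k}\E_{x\in\M_N}w_g(x)^{2^k}\,\E_{u\in gV_g}\prod_{\omega\in\{0,1\}^k}\mu\big(gx+u+g(\omega\cdot\vv)\big).$$
For all but a proportion $O(q^{-m})$ of the $\vv$, the shifts $g(\omega\cdot\vv)$ are distinct. They lie in $H$ and have degree less than $L+m\leq M/(4p)$. An admissible prime $\pi$ satisfies $\pi\neq g$ and $3\deg\pi\leq N$, so by Lemma \ref{deriv} its square divides $(gx)'$ with probability $|\pi|^{-2}$. By Lemma \ref{support}, the set of $x$ for which $w_g(x)>0$ but $gx$ is not good therefore has density $O(q^{-M/(4p)})$. Since $gV_g=g^pH_{M-pm}$, Proposition \ref{line} applies to all the remaining terms. We conclude that
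$$ \|F_g\|_{U^k(\M_N;G_L)}^{2^k}\ll q^{-m}+q^{-M/(4p)}+q^{-cM}.$$
Together with \eqref{decomp} and the triangle inequality, this proves the theorem in this case.

When $f=\mu$ and $q$ is even, we use Theorem \ref{even}, whose proof below does not depend on this section. The $2^k$ elements $\omega\cdot\vv$ are distinct for all but a proportion $O(q^{-L})$ of the $\vv\in G_L^k$. Applying Theorem \ref{even} to these shifts gives the claim.

Finally let $f=\lambda$, and let $\delta\leq1$ be an exponent that works for $\mu$. We have $\lambda=\sum_d\mu_d$, where $d$ ranges over the monic polynomials and $\mu_d(x):=1_{d^2\mid x}\,\mu(x/d^2)$. The $\mu_d$ have disjoint supports. Thus the sum over $\deg d>\delta L/4$ is bounded by $1$ and has $L^1$ norm $O(q^{-\delta L/4})$. If $e:=\deg d\leq\delta L/4$, then
$$ \|\mu_d\|_{U^k(\M_N;G_L)}\leq\|\mu_d\|_{U^k(\M_N;d^2G_{L-2e})}\leq\|\mu\|_{U^k(\M_{N-2e};G_{L-2e})}\ll q^{-\delta L/2}.$$
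There are $O(q^{\delta L/4})$ such $d$, and Lemma \ref{basic}(i) completes the proof of Theorem \ref{local}.

\section{A product formula in characteristic two}\label{product-sec}

In this section and the next, $q$ is even. Every derivative then lies in $H$, and so is a square. We need a substitute for \eqref{pellet}. Its shape is already visible in the identity $\Berl(t^3+at^2+d)=1+a^3/d$: each root of the derivative contributes an additive character of a rational function.

Let $f$ be monic with $f'=b^2\neq0$, and let $\beta$ be a simple root of $b$. For $u\in H$ we have a Taylor expansion
\begin{equation}\label{taylor}
(f+u)(\beta+z)=c_0+c_2z^2+c_3z^3+\cdots.
\end{equation}
Here $c_0$ and $c_2$ are affine functions of $u$, while $c_3=b'(\beta)^2$ is a non-zero constant. If $\pi$ is the minimal polynomial of $\beta$, we define
$$ \Psi_{f,\pi}(u):=\psi\Big(\operatorname{Tr}_{\F_q(\beta)/\F_q}\frac{c_2^3}{c_0c_3^2}\Big)$$
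when $c_0\neq0$, and $\Psi_{f,\pi}(u):=0$ otherwise, with $\psi$ as in \eqref{berl}. The \emph{powerful part} of $b$ is the product of the prime powers $\pi^e\|b$ with $e\geq2$.

\begin{proposition}[Product formula]\label{product} Let $f$ be monic with $f'=b^2\neq0$. Let $R\neq0$ be a multiple of the powerful part of $b$, let $\ell\geq2$ satisfy $\deg R+\ell\leq\deg b$, and let $U:=\{(Rs)^2:s\in G_\ell\}$. Then either $\mu$ vanishes on $f+U$, or there is a polynomial $P$ of degree at most $4$ on the $\F_q$-vector space $U$ such that
$$ \mu(f+u)=(-1)^{\deg f}\psi(P(u))\prod_{\pi\mid b,\ \pi\nmid R}\Psi_{f,\pi}(u)\qquad\text{for all }u\in U.$$
\end{proposition}

\begin{proof} If $f$, $b$ and $R$ have a common root, then it is a multiple root of every $f+u$, and $\mu$ vanishes on $f+U$. Assume that they do not. Let $\Omega$ be the set of roots of $b$ that are not roots of $R$; these are all simple roots of $b$. We work on the affine space
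$$ \overline U:=\{R^2S(t^2):S\in\overline\F_q[t],\ \deg S<\ell\},$$
and write $c_{j,\beta}$ for the coefficients in \eqref{taylor}. As $\ell\geq2$, the equations $c_{0,\beta}=0$ with $\beta\in\Omega$ define distinct hyperplanes, and $c_{2,\beta}$ is not identically zero on the hyperplane $c_{0,\beta}=0$. By \eqref{disc}, $\disc(f+u)$ is a non-zero constant times $\prod_{\beta\in\Omega}c_{0,\beta}^2$. So these hyperplanes are the only possible poles of the rational function $\Berl(f+u)$. With $\wp(y):=y^2+y$, define
\begin{equation}\label{pdef}
P(u):=\Berl(f+u)+\wp\Big(\sum_{\beta\in\Omega}\frac{\beta c_{2,\beta}^2}{c_{0,\beta}c_{3,\beta}}\Big)+\sum_{\beta\in\Omega}\frac{c_{2,\beta}^3}{c_{0,\beta}c_{3,\beta}^2}.
\end{equation}
Both sums are defined over $\F_q$, and $\psi\circ\wp=1$ on $\F_q$. Hence \eqref{berl} gives the stated formula when $f+u$ is squarefree. For the other $u\in U$, both $\mu(f+u)$ and the product over $\pi$ vanish. It remains to show that $P$ is a polynomial, and then to bound its degree.

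Fix $\beta\in\Omega$ and drop it from the subscripts. Let $\mathcal O$ be the completed local ring at the generic point of the hyperplane $c_0=0$. It is a complete discrete valuation ring with uniformizer $c_0$, in which $c_2$ and $c_3$ are units. Modulo $c_0$, the polynomial $f+u$ has a double root at $\beta$ and no other multiple root. By Hensel's lemma,
$$ (f+u)(\beta+z)=(z^2+\sigma z+\tau)(e_0+e_1z+\cdots)$$
over $\mathcal O$, with $\sigma\equiv\tau\equiv0$, $e_0\equiv c_2$ and $e_1\equiv c_3$ modulo $c_0$. Comparing the coefficients of $1$ and $z$ gives $\tau=c_0/e_0$ and $\sigma=c_0e_1/e_0^2$. The two roots that reduce to $\beta$ contribute
$$ \frac{\beta^2+\beta\sigma+\tau}{\sigma^2}=\wp\Big(\frac{\beta e_0^2}{c_0e_1}\Big)+\frac{e_0^3}{c_0e_1^2}\in\wp\Big(\frac{\beta c_2^2}{c_0c_3}\Big)+\frac{c_2^3}{c_0c_3^2}+\mathcal O$$
to the sum in \eqref{berl}. Every other pair of roots has distinct reductions and makes an integral contribution. Since $\wp$ is additive, $P$ has no pole along this hyperplane. Thus $P$ is a polynomial.

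To bound the degree, it suffices to show that $P(su)$ has degree at most $4$ in the indeterminate $s$ whenever $u\in\overline U$ is non-zero and has no root in $\Omega$, as such $u$ are Zariski dense. For the rest of this proof, $|\cdot|$ is an absolute value on an algebraic closure of $\overline\F_q((1/s))$ which is trivial on $\overline\F_q$ and has $|s|>1$. At the point $su$ we have $|c_{0,\beta}|=|s|$ and $|c_{2,\beta}|\leq|s|$. The last two terms of \eqref{pdef} therefore have absolute value at most $|s|^2$.

Let $\alpha$ and $\alpha+z$ be distinct roots of the separable polynomial $f+su$, with $|\alpha+z|\leq|\alpha|$, and put $\rho:=\max(1,|\alpha|)$. This pair contributes at most $(\rho/|z|)^2$ in absolute value to $\Berl(f+su)$, so it is enough to prove that $\rho/|z|\leq|s|^2$. Let $Y:=\max(\rho^{\deg f},|s|\rho^{\deg u})$. The $j$-th Taylor coefficient of $f+su$ at $\alpha$ has absolute value at most $Y\rho^{-j}$, and the first one is $f'(\alpha)$. Since $|z|\leq\rho$, the equation $(f+su)(\alpha+z)=0$ forces $|f'(\alpha)|\leq Y|z|/\rho^2$. In other words,
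\begin{equation}\label{sep}
\frac\rho{|z|}\leq\frac{Y}{\rho|f'(\alpha)|}.
\end{equation}

Suppose that $\rho>1$. Then $f(\alpha)=su(\alpha)$ gives $Y=|s|\rho^{\deg u}$. As $\deg u\leq\deg f'$, the right-hand side of \eqref{sep} is at most $|s|$.

Suppose instead that $\rho=1$. Then $Y=|s|$, and we need $|f'(\alpha)|\geq1/|s|$. Let $\gamma\in\overline\F_q$ be the reduction of $\alpha$; we may assume that $b(\gamma)=0$. We have $|u(\alpha)|=|f(\alpha)|/|s|<1$, so $u(\gamma)=0$ and hence $\gamma\notin\Omega$. Thus $R(\gamma)=0$, so $f(\gamma)\neq0$ and $|u(\alpha)|=1/|s|$. The hypothesis on $R$ shows that $u$ vanishes at $\gamma$ to at least the same order as $f'$. Therefore $|f'(\alpha)|\geq|u(\alpha)|=1/|s|$, as required.
\end{proof}

\section{Chowla in characteristic two}\label{even-sec}

We now prove Theorem \ref{even}, following the same plan as in odd characteristic. We may assume that $N$ is large. Put
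$$ n:=\lfloor N/(20k)\rfloor,\qquad m:=\lfloor n/(10k)\rfloor.$$
Let $\mathcal G$ be the set of $g\in\Pri_m$ for which none of the polynomials $g(h_i-h_1)$, $2\leq i\leq k$, is a square. Each $i$ excludes at most one prime. For $g\in\mathcal G$ and $x\in\M_N$, define $b_i=b_i(x)$ by
$$ b_i^2=(g(x+h_i))'.$$
The fibres of each map $x\mapsto b_i(x)$ are the cosets of $V_g:=gH_{N-m}$. Counting dimensions, we see that the distribution of $b_i$ is at most $q$ times the uniform distribution on $G_{\lceil(N+m)/2\rceil}$.

For $i\geq2$, the difference $b_i-b_1$ is non-zero and independent of $x$, and it has $O(1)$ prime factors of degree $n$. Let $\mathcal T_g$ be the set of tuples $(\pi_1,\ldots,\pi_k)$ of distinct primes of degree $n$ such that $\pi_1$ divides none of these differences. Then $|\mathcal T_g|\gg(q^n/n)^k$. Define the $V_g$-invariant weight
$$ w_g(x):=q^{kn}\,\E_{(\pi_1,\ldots,\pi_k)\in\mathcal T_g}\prod_{i=1}^k1_{\pi_i\mid b_i(x)}.$$
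If no $b_i$ is zero, then $w_g\ll N^k$. The remaining $x$ have density $O(q^{-N/2})$, and $w_g\leq q^{N/20}$ everywhere. Hence $\|w_g\|_2\ll N^k$.

\begin{lemma}[Orthogonality of the weights]\label{orth} The functions $w_g-1$, $g\in\mathcal G$, are pairwise orthogonal.
\end{lemma}

\begin{proof} Let $g\neq\tilde g$, and put $Q:=(g\tilde g)'$. This is non-zero and has degree less than $2m<n$. The identity $Qy=g(\tilde gy)'+\tilde g(gy)'$ shows that $B:=QG_{N-2m}$ is contained in $V_g+V_{\tilde g}$. Since $N-2m\geq2kn$, the polynomial $gx$ is uniformly distributed modulo $(\pi_1\cdots\pi_k)^2$ as $x$ ranges over any coset of $B$. Lemma \ref{deriv} then gives $P_B(w_g-1)=0$. Therefore $P_{V_{\tilde g}}(w_g-1)=P_{V_g+V_{\tilde g}}(w_g-1)=0$. As $w_{\tilde g}-1$ is $V_{\tilde g}$-invariant, the claim follows.
\end{proof}

Consequently $\|\E_{g\in\mathcal G}w_g-1\|_2\ll N^{k+1}q^{-m/2}$. Let $X_g$ be the set of $x\in\M_N$ such that, for every $i$, one has $\deg b_i\geq N/2$ and the powerful part of $b_i$ has degree at most $m$. This set is $V_g$-invariant. There are $O(q^{e/2})$ powerful monic polynomials of degree $e$, each being a square times a cube, so the complement of $X_g$ has density $O(q^{-m/2})$. Also $\mu(g(x+h_i))=-\mu(x+h_i)$ outside a set of density $q^{-m}$. By Cauchy-Schwarz, the average in Theorem \ref{even} therefore equals
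\begin{equation}\label{weighted}
\pm\E_{g\in\mathcal G}\E_{x\in\M_N}1_{X_g}(x)w_g(x)\prod_{i=1}^k\mu(g(x+h_i))^{a_i}+O(N^{k+1}q^{-m/4}).
\end{equation}

Fix $g$ and a coset of $V_g$ in $X_g$ on which $w_g>0$. The $b_i$ are constant on this coset, and we may fix $(\pi_1,\ldots,\pi_k)\in\mathcal T_g$ with $\pi_i\mid b_i$ for all $i$. Let $R$ be the product of $g$ and the powerful parts of $b_1,\ldots,b_k$, so that $\deg R\leq(k+1)m\leq n/5$. Put
$$ \ell:=\lfloor N/2\rfloor-\deg R,\qquad U:=\{(Rs)^2:s\in G_\ell\}\subset gV_g.$$
We claim that for each $x$ in our coset, with $f_i:=g(x+h_i)$, one has
\begin{equation}\label{even-goal}
\Big|\E_{u\in U}\prod_{i=1}^k\mu(f_i+u)^{a_i}\Big|^{2^{10k}}\ll q^{-n/2}.
\end{equation}
Assume this for the moment. Since $w_g$ is non-negative with mean one, \eqref{weighted} is then
$$ O\big(q^{-n/2^{10k+1}}+N^{k+1}q^{-m/4}\big)=O\big(q^{-N/2^{20k}}\big),$$
which is the theorem.

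To prove \eqref{even-goal}, we apply Proposition \ref{product} to each $f_i$. We may assume that the second alternative holds in each case. Note that $\pi_i$ divides $b_i$ exactly once and does not divide $R$, and that $\pi_1\nmid b_i$ for $i\geq2$. Let $d_1,\ldots,d_{2k}$ be the polynomials
$$ 1,\quad\pi_2,\ldots,\pi_k,\quad b_1/\pi_1,\ldots,b_k/\pi_k.$$
They are coprime to $\pi_1$ and have degree at most $(N+m)/2-n$. Hence the groups
$$ U_j:=\{(Rd_js)^2:s\in G_{\lfloor n/2\rfloor}\}$$
are contained in $U$, and reduction modulo $\pi_1$ is injective on each of them.

The product in \eqref{even-goal} can now be written as $\pm F\Psi_1\cdots\Psi_{2k}$, where $F:=\Psi_{f_1,\pi_1}$. Here $\Psi_1$ collects the factors $\psi(P(u))$. If $d_j$ is $\pi_i$ or $b_i/\pi_i$, then $\Psi_j$ is the product of the $\Psi_{f_i,\pi}^{a_i}$ over the primes $\pi\mid d_j$ not dividing $R$. For such a prime, the coefficient $c_0$ is constant on each coset of $U_j$. On that coset $\Psi_{f_i,\pi}$ is therefore either zero or an additive character of a cubic polynomial. So each $\Psi_j$ has degree $<5$ along $U_j$, and Lemma \ref{vdc} bounds the left-hand side of \eqref{even-goal} by
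$$ \E_{\vv\in U_1^5\times\cdots\times U_{2k}^5}|\E_{u\in U}\partial_\vv F(u)|.$$

Let $\beta$ be a root of $\pi_1$, and let $E:=\F_q(\beta)$. For all but a proportion $O(q^{-n/2})$ of the $\vv$, the values $\delta_\omega:=(\omega\cdot\vv)(\beta)$, $\omega\in\{0,1\}^{10k}$, are distinct. Fix such a $\vv$. If $u=y^2$, then $u(\beta+z)=y(\beta)^2+y'(\beta)^2z^2+\cdots$. Since $\ell\geq2n$, the polynomial $y=Rs$ is uniformly distributed modulo $\pi_1^2$. The pair $(c_0,c_2)$ attached to $f_1+u$ is thus uniformly distributed in $E^2$, and
$$ \E_{u\in U}\partial_\vv F(u)=\E_{c_0,c_2\in E}\,\psi\Big(\operatorname{Tr}_{E/\F_q}\sum_\omega\frac{(c_2+\gamma_\omega)^3}{c_3^2(c_0+\delta_\omega)}\Big)$$
for some $\gamma_\omega\in E$ with $\gamma_0=0$, where terms with a vanishing denominator count as zero. For each $c_2\neq0$, the average over $c_0$ is $O(q^{-n/2})$ by Theorem \ref{weil}(ii). The value $c_2=0$ contributes at most $q^{-n}$. This proves \eqref{even-goal}, and with it Theorem \ref{even}.

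\begin{remark}\label{why} In characteristic two, $\deg b_i$ is about equal to the dimension of $U$. One prime factor of moderate size is then all that is needed, and the weight can impose this on all $k$ shifts at once. For odd $p$, making a single polynomial good uses most of the range of moduli available in Lemma \ref{type1}. That suffices for the Gowers norms, because Lemma \ref{basic}(ii) lets us restrict to shifts that share a derivative. It does not suffice for general shifts.
\end{remark}

\section{Chowla in uniform density}\label{density-sec}

We now prove Theorem \ref{density}. Here $q$ is arbitrary. By translating $x$ we may assume that $h_1=0$. Fix $L\geq1$ such that $G_L$ contains all the shifts, both before and after this translation. Implied constants may now also depend on $L$. For a prime $\pi$, put $\epsilon_\pi:=f_1(\pi)\cdots f_k(\pi)\in\{-1,1\}$.

\begin{lemma}[Dilation by primes]\label{primes} There is $\delta>0$ such that, whenever $m\geq1$ and $m+L\leq N$,
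$$ \Sigma_m:=\E_{\pi\in\Pri_m}\epsilon_\pi\,\E_{x\in\M_N}\prod_{i=1}^kf_i(x+\pi h_i)=O(q^{-\delta m}).$$
\end{lemma}

\begin{proof} Define $\nu$ on $G_{m+1}$ by $\nu(\pi):=\epsilon_\pi q^{m+1}/|\Pri_m|$ for $\pi\in\Pri_m$, and $\nu:=0$ elsewhere. Then $\Sigma_m$ is the mean of $\nu(g)f_1(x)\prod_{i\geq2}f_i(x+gh_i)$ over $(x,g)\in\M_N\times G_{m+1}$. The factor $f_i(x+gh_i)$ is invariant under the group $\{(-vh_i,v):v\in G_{m+1}\}$. By Lemma \ref{vdc},
$$ |\Sigma_m|^{2^{k-1}}\leq\E_{v_2,\ldots,v_k\in G_{m+1}}|\E_g\partial_{v_2}\cdots\partial_{v_k}\nu(g)|\,|\E_x\partial_{-v_2h_2}\cdots\partial_{-v_kh_k}f_1(x)|.$$
For $i\geq2$ the group $h_iG_{m+1}$ has bounded index in $G_{m+L}$. Cauchy-Schwarz therefore gives
$$ |\Sigma_m|\ll\|\nu\|_{U^k(G_{m+1};G_{m+1})}\,\|f_1\|_{U^k(\M_N;G_{m+L})}.$$
In view of Theorem \ref{local}, it suffices to show that the first norm is $O(1)$. Since $|\nu|\ll m$, this will follow if, for uniformly random $(g,\vv)\in G_{m+1}^{k+1}$, the $2^k$ polynomials $g+\omega\cdot\vv$ all lie in $\Pri_m$ with probability $O(m^{-2^k})$.

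We use Selberg's sieve, and may assume that $m$ is large. Let $\varpi$ range over the primes of degree at most $m/2^{k+2}$. Let $A_\varpi$ be the event that $\varpi$ divides one of the $g+\omega\cdot\vv$, and let $\rho_\varpi<1$ be its probability. These linear forms are pairwise independent, so
$$ 2^k/|\varpi|-O(|\varpi|^{-2})\leq\rho_\varpi\leq2^k/|\varpi|.$$
Let $d$ range over the products of distinct $\varpi$ with $\deg d\leq m/2$, and put
$$ \Xi:=\sum_d\prod_{\varpi\mid d}\frac{\rho_\varpi-1_{A_\varpi}}{1-\rho_\varpi},\qquad S:=\sum_d\prod_{\varpi\mid d}\frac{\rho_\varpi}{1-\rho_\varpi}.$$
For any two such $d_1,d_2$, the events $A_\varpi$ with $\varpi\mid d_1d_2$ are independent. Hence $\E\,\Xi^2=S$. On the other hand $\Xi=S$ when no $A_\varpi$ occurs, so the probability in question is at most $1/S$. Now form a random product by including each $\varpi$ independently with probability $\rho_\varpi$. Its expected degree is at most $m/4$, and its degree is at most $m/2$ with probability $S\prod_\varpi(1-\rho_\varpi)$. Markov's inequality gives $1/S\leq2\prod_\varpi(1-\rho_\varpi)\ll m^{-2^k}$, as required.
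\end{proof}

\begin{lemma}[Entropy decrement]\label{entropy} If $M\geq1$ and $N\geq2q^M+M+L+1$, then
$$ \sum_{m=1}^M\frac{|c_{N-m}|^2}m\ll1.$$
\end{lemma}

\begin{proof} Let $x$ be uniformly distributed in $\M_N$, and consider the random variables
$$ Y_m:=(x\bmod\pi)_{\pi\in\Pri_m},\qquad Z_m:=(f_i(x+u))_{1\leq i\leq k,\ u\in G_{m+L}}.$$
The primes of degree at most $M$ have total degree at most $2q^M\leq N$. So the residues that make up $Y_1,\ldots,Y_M$ are uniform and jointly independent. Write $Y_{<m}:=(Y_1,\ldots,Y_{m-1})$, and let $\mathbf H$ and $\mathbf I$ denote entropy and mutual information. The variable $Z_{m+1}$ consists of $q$ translates of $Z_m$, and translating $x$ only permutes the values of $Y_{<m+1}$. Hence, for $m\leq M$,
$$ \mathbf H(Z_{m+1}\mid Y_{<m+1})\leq q\,\mathbf H(Z_m\mid Y_{<m+1})\leq q\big(\mathbf H(Z_m\mid Y_{<m})-\mathbf I(Z_m;Y_m)\big),$$
where the second step uses the independence of $Y_m$ and $Y_{<m}$. Dividing by $q^{m+1}$ and summing, we obtain
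\begin{equation}\label{info}
\sum_{m=1}^Mq^{-m}\,\mathbf I(Z_m;Y_m)\leq\mathbf H(Z_1)\ll1.
\end{equation}

The quantity
$$ \Phi_m:=\E_{\pi\in\Pri_m}\epsilon_\pi\sum_{u\in G_m}(1_{\pi\mid x+u}-q^{-m})\prod_{i=1}^kf_i(x+u+\pi h_i)$$
is a function of $Z_m$ and $Y_m$. Let $\Phi_m^*$ be the same function with $Y_m$ replaced by an independent copy. Conditionally on $Z_m$, the variable $\Phi_m^*$ is an average of $|\Pri_m|$ independent variables which have mean zero and are bounded by $2$. By the Gibbs variational inequality and Hoeffding's lemma,
$$ \tau\,\E\,\Phi_m\leq\mathbf I(Z_m;Y_m)+\log\E\,e^{\tau\Phi_m^*}\leq\mathbf I(Z_m;Y_m)+2\tau^2/|\Pri_m|$$
for all real $\tau$. Optimizing in $\tau$ gives $(\E\,\Phi_m)^2\leq16mq^{-m}\mathbf I(Z_m;Y_m)$. By \eqref{info}, it follows that $\sum_{m\leq M}(\E\,\Phi_m)^2/m\ll1$.

Finally, $f_i(\pi y)=f_i(\pi)f_i(y)$ unless $\pi\mid y$. Translating $x$ by $u$, we find that
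$$ \E\,\Phi_m=\E_{\pi\in\Pri_m}\epsilon_\pi\,\E_{x\in\M_N}(q^m1_{\pi\mid x}-1)\prod_{i=1}^kf_i(x+\pi h_i)=c_{N-m}-\Sigma_m+O(q^{-m}).$$
The claim now follows from Lemma \ref{primes}.
\end{proof}

To finish the proof of Theorem \ref{density}, we may assume that $T$ is large. Take $M:=\lfloor\frac12\log_qT\rfloor$, and put $N_0:=2q^M+M+L+1\ll T^{1/2}$. We sum the bound of Lemma \ref{entropy} over all $N\geq N_0$ with $A<N\leq A+T+M$. Each $|c_j|^2$ with $j\geq N_0$ and $A<j\leq A+T$ is counted with total weight $\sum_{m\leq M}1/m\geq\log M$. Therefore
$$ \sum_{A<j\leq A+T}|c_j|^2\ll N_0+\frac{T+M}{\log M}\ll\frac T{\log\log T},$$
and the theorem follows.

\end{document}
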